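# Twisted Fuglede–Kadison determinants beyond abelian representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lück proved that, over a residually finite group, twisting an integral group ring matrix by a representation of $\mathbb Z^d$ scales its von Neumann rank and leaves its Fuglede–Kadison determinant positive. We extend this in three directions.

- We prove the optimal determinant bound for sofic groups, with $\mathbb Z^d$ replaced by any member of a class containing all amenable, 3-manifold and virtually special groups.
- We prove that every complex matrix over a virtually locally indicable group is of determinant class.
- With no hypothesis on the group, we prove the rank formula for all 2-dimensional representations, and a sharp determinant inequality for all representations with amenable image.

## 1. Introduction

Let $G$ be a group, $A=\sum_g A_g\,g$ a nonzero $r\times s$ matrix over $\mathbb CG$, and $\rho\colon G\to GL_n(\mathbb C)$ a representation. Put
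$$A_\rho=\sum_g (A_g\otimes\rho(g))\,g,\qquad \theta(\rho,A)=\min\{|{\det}_{\mathbb C}\rho(g)| : A_g\ne0\}.$$
The matrix $A_\rho$ describes Lück's twisting functor $\eta_V$ when $\rho(g)$ is the matrix of $g^{-1}$ on $V$, acting on row vectors. We write $\operatorname{rk}$ for the von Neumann rank and $\det$ for the Fuglede–Kadison determinant. A matrix is of *determinant class* if its determinant is positive.

Lück asked [L, Questions 0.1 and 0.3] when
$$\operatorname{rk}A_\rho=n\operatorname{rk}A, \tag{R}$$
and whether twisting preserves determinant class. His main theorem assumes that $G$ is countable and residually finite, that $A$ is over $\mathbb ZG$, and that $\rho$ is pulled back along an epimorphism $G\to\mathbb Z^d$. It gives (R), the norm upper bound for $\det A_\rho$, and an explicit positive lower bound. If the epimorphism splits, the lower bound is
$$\det A_\rho\ \ge\ \theta(\rho,A)^{\operatorname{rk}A}. \tag{D}$$
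This is an equality for $A=g$.

### The best previous results

- Formula (R) holds for all $\rho$ if $G$ is sofic (Boschheidgen–Jaikin-Zapirain [BJ]) or locally indicable (Kielak–Sun [KS]).
- For residually finite groups, Liu [Liu] proved log-convexity of the regular determinant of a square matrix under twisting by real characters. Duan [Du] extended this to several variables.
- For compact orientable irreducible 3-manifolds with infinite fundamental group and empty or incompressible toral boundary, Duan [Du] proved that every $SL_n(\mathbb C)$-twist of the cellular chain complex is $L^2$-acyclic and of determinant class. Bénard and Raimbault [BR] had treated representations near the holonomy.
- Over sofic groups, matrices with algebraic coefficients are of determinant class [DLMSY, J]. The bounds involve denominators and Galois conjugates, so they do not pass to transcendental representations.
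- For arbitrary complex matrices, determinant class is known over virtually abelian groups (see [L]) and virtually free groups [Sa]. Wang, Wang and Yang [WWY] recently proved it for injective square matrices over (torsion-free abelian)$\,\rtimes\,\mathbb Z$. They also showed that it fails over lamplighter groups.

### New results

Call a group $Q$ *residually rationally solvable* if it has normal subgroups $Q=Q_0\ge Q_1\ge\cdots$ with trivial intersection and with each $Q_j/Q_{j+1}$ torsion-free abelian.

Let $\mathcal R$ be the smallest class containing these groups and closed under directed unions and under extensions with amenable quotient. Define $\mathcal F\subset\mathcal R$ in the same way, starting from the free groups.

The class $\mathcal F$ contains all amenable groups, all free-by-cyclic groups and all 3-manifold groups [KL]. The class $\mathcal R$ also contains all virtually residually torsion-free nilpotent groups, hence all virtually special groups and braid groups. Groups in $\mathcal R$ are sofic [ES2].

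**Theorem A.** *Let $G$ be sofic, and let $\rho$ be any representation that factors through a group in $\mathcal R$. Then (D) holds for every matrix $A$ over $\mathbb ZG$.*

**Theorem B.** *If $G$ is virtually locally indicable, then every matrix over $\mathbb CG$ is of determinant class. In particular, $\det A_\rho>0$ for all $A$ and all $\rho$.*

Theorem B applies to all torsion-free one-relator groups and all bi-orderable groups. It assumes neither soficity nor amenability.

**Theorem C.** *Let $G$ be any group and $A$ a matrix over $\mathbb CG$.*

1. *Formula (R) holds if $n\le2$, or if $\rho$ factors through a group in $\mathcal F$.*
2. *If $\rho(G)$ is amenable as a discrete group, then $\det A_\rho\ge\theta(\rho,A)^{\operatorname{rk}A}(\det A)^n$.*
3. *The function $\varphi\mapsto\log\det A_{e^\varphi}$ on $\operatorname{Hom}(G,\mathbb R)$ is either identically $-\infty$, or finite and convex.*

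Theorem C removes residual finiteness, integrality and the splitting hypothesis from Lück's theorem. It recovers (D) whenever $\rho(G)$ is amenable and $\det A\ge1$. This generality matters, since non-sofic groups have now been constructed (see [FF]) and a counterexample to the Determinant Conjecture has been announced [O].

**Corollary D.** *Let $X$ be a finite free $G$-CW-complex with chosen lifts of cells, where $G$ is virtually locally indicable or lies in $\mathcal R$. For every $\rho$, the twisted $L^2$-chain complex is of determinant class. It is $L^2$-acyclic if $X$ is.*

*If $G\in\mathcal R$, the absolute value of its $L^2$-torsion is at most $Cn(1+\log\max_{g\in S}\|\rho(g)\|)$. Here $C$ and the finite set $S=S^{-1}$ are independent of $\rho$ and $n$.*

For these groups, twisted $L^2$-torsion is therefore defined on the whole representation variety, as envisaged in [L, §10.3].

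We do not settle Lück's questions for all pairs $(G,\rho)$. For example, our results do not give determinant class for transcendental representations of $SL_3(\mathbb Z[x])$.

Sections 3–5 prove Theorem C. Sections 6–8 prove Theorems B and A.

## 2. Preliminaries

A *tracial algebra* is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. We extend $\tau$ to square matrices without normalising. We write $\mathcal U(M)$ for the algebra of affiliated operators and $\mathcal N(G)$ for the group von Neumann algebra.

For a matrix $T$ over $M$, let $\mu_T$ be the spectral measure of $TT^*$. Then
$$\operatorname{rk}T=\mu_T((0,\infty)),\qquad \log\det T=\tfrac12\int_{(0,\infty)}\log\lambda\,d\mu_T .$$
For square $T$, the *regular determinant* $\Delta(T)$ is $\det T$ if $T$ has full rank, and $0$ otherwise.

**(P1) Norms and minors.** We have $\det T\le\|T\|^{\operatorname{rk}T}$. If $B$ is a square submatrix of $T$ of size $\operatorname{rk}T$, then $\det T\ge\Delta(B)$.

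Indeed, $\log\det T$ is the integral of the logarithm of the generalised singular values over $(0,\operatorname{rk}T)$. Passing to a submatrix does not increase these values.

**(P2) Semicontinuity.** Suppose that the matrices $T_j$ have uniformly bounded norms, that $c_j>0$, and that the moments of $c_j\mu_{T_j}$ converge to those of $\mu_T$. Then $c_j\mu_{T_j}\to\mu_T$ weakly, and
$$\limsup c_j\log\det T_j\le\log\det T.$$
To see this, integrate the continuous function $\max(\log\lambda,-\lambda/\delta)$, which vanishes at $0$, and let $\delta\downarrow0$. For square matrices the same inequality holds for $\Delta$, using $\log(\lambda+\delta)$.

**(P3) Log-integrable operators** [HS, §2]. The set
$$\mathcal E(M)=\{x\in\mathcal U(M):\tau(\log(1+|x|))<\infty\}$$
is an algebra, and $\Delta$ extends multiplicatively to it. Its units are exactly its elements with $\Delta>0$. The same holds for $M_k(\mathcal E(M))=\mathcal E(M_k(M))$.

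Consequently, for a square block matrix over $M$ with $\Delta(P)>0$, the Schur complement $a-uP^{-1}v$ has entries in $\mathcal E(M)$, and
$$\Delta\begin{pmatrix}P&v\\u&a\end{pmatrix}=\Delta(P)\,\Delta(a-uP^{-1}v). \tag{1}$$
The two block unitriangular factors in the elimination have $\Delta=1$, since each is conjugate to its inverse.

**(P4) Sofic groups.** If $G$ is sofic, then (R) holds for every complex matrix and every representation [BJ]. Moreover, $\det A\ge1$ for every matrix over $\mathbb ZG$ [ES1].

### Slices

Call $\rho$ *unimodular* if $|\det_{\mathbb C}\rho(g)|=1$ for all $g$. A *gauge* is a block diagonal complex matrix whose $n\times n$ blocks have determinants of modulus $1$.

Write $M[G]=M\otimes\mathbb CG\subset M\bar\otimes\mathcal N(G)$. Matrices over $M[G]$ are twisted by the same formula as before.

Let $\pi\colon G\to\Gamma$ be an epimorphism with kernel $K$, and choose lifts $t_p$ of the elements $p\in\Gamma$. With respect to $\ell^2G=\bigoplus_p\ell^2(K)t_p$, right multiplication by a matrix $A$ over $M[G]$ has the blocks
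$$\widehat A(p,q)=\sum_{p\pi(g)=q}A_g\,t_pgt_q^{-1}.$$
These are matrices over $M[K]$. The map $A\mapsto\widehat A$ respects products and adjoints. For square $A$ we have $\tau(\widehat A(p,p))=\tau(A)$. Also
$$\widehat{A_\rho}(p,q)=(I\otimes\rho(t_p))^{-1}\,\widehat A(p,q)_\rho\,(I\otimes\rho(t_q)). \tag{2}$$

The next lemma is the standard Følner argument; compare [DM].

**Lemma 1.** *Suppose that $\Gamma$ is amenable, with right Følner net $(F_j)$. Let $S\subset\Gamma$ be a finite set containing $1$ and $\pi(\operatorname{supp}A)$. Let $A_j$ be the submatrix of $\widehat A$ with rows in $F_j$ and columns in $F_jS$. Then $\|A_j\|\le\|A\|$, and*
$$|F_j|^{-1}\mu_{A_j}\to\mu_A\ \text{ weakly},\qquad |F_j|^{-1}\operatorname{rk}A_j\to\operatorname{rk}A .$$

*Proof.* The norm bound is clear. The diagonal block of $(A_jA_j^*)^m$ at $p$ equals that of $(\widehat A\widehat A^*)^m$ whenever $p(SS^{-1})^m\subset F_j$. This proves convergence of the moments.

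Let $Z$ be a closed submodule over $M\bar\otimes\mathcal N(G)$. Let $Z'\subset Z$ be a closed submodule over $M\bar\otimes\mathcal N(K)$ supported on a finite set $F\subset\Gamma$. The projection onto $Z'$ is dominated by the compression to $F$ of the projection onto $Z$. Hence $\dim_KZ'\le|F|\dim_GZ$.

Applying this to kernels and to closures of images gives
$$|F_j|\operatorname{rk}A\le\operatorname{rk}A_j\le|F_jS|\operatorname{rk}A.\qquad\square$$

## 3. Real characters

**Proposition 2.** *Let $G$ be any group, $A$ a matrix over $\mathbb CG$, and $k=\operatorname{rk}A$. For every $\varphi\in\operatorname{Hom}(G,\mathbb R)$ we have $\operatorname{rk}A_{e^\varphi}=k$. The function $f(\varphi)=\log\det A_{e^\varphi}\in[-\infty,\infty)$ is convex, and*
$$f(0)+k\min_{\operatorname{supp}A}\varphi\ \le\ f(\varphi)\ \le\ f(0)+k\max_{\operatorname{supp}A}\varphi .$$

*Proof.* We use the subharmonicity of the determinant, which goes back to Brown [Br]. For $0<\varepsilon<1$ put
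$$u_\varepsilon(\varphi)=\tau\log(\varepsilon+A_{e^\varphi}A_{e^\varphi}^*).$$
Fix $\varphi,\psi\in\operatorname{Hom}(G,\mathbb R)$. The block matrix $S(z)=(A_{e^{\psi+z\varphi}}\ \ \sqrt\varepsilon I)$ is holomorphic in $z\in\mathbb C$, and $R=SS^*$ is invertible. Differentiation gives
$$\partial_{\bar z}\partial_z\,\tau\log R=\tau\bigl(R^{-1}S'(I-S^*R^{-1}S)S'^*\bigr)\ge0,$$
because $S^*R^{-1}S$ is a projection.

For real $y$, the map $g\mapsto e^{iy\varphi(g)}g$ extends to a trace-preserving automorphism of $\mathcal N(G)$. Thus $\tau\log R$ is independent of $\operatorname{Im}z$, and so it is convex in $\operatorname{Re}z$. Hence $u_\varepsilon$ is convex.

By dominated convergence,
$$u_\varepsilon(\varphi)/\log(1/\varepsilon)\longrightarrow\operatorname{rk}A_{e^\varphi}-r\qquad(\varepsilon\to0).$$
The rank is therefore a bounded convex function on a vector space, so it is constant. It follows that $u_\varepsilon-(r-k)\log\varepsilon$ decreases to $2f$, and so $f$ is convex.

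For $t>1$, convexity and (P1) give
$$f(\varphi)\le(1-t^{-1})f(0)+t^{-1}k\Bigl(\log\sum_g\|A_g\|+t\max_{\operatorname{supp}A}\varphi\Bigr).$$
Letting $t\to\infty$ proves the upper bound. Applying it to $A_{e^\varphi}$ and $-\varphi$ proves the lower bound. $\square$

This proves Theorem C(3).

Every representation can be written as $\rho=e^\varphi\rho_0$, where $\varphi=\frac1n\log|\det_{\mathbb C}\rho|$ and $\rho_0$ is unimodular. If $\rho$ factors through a group $Q$, so does $\rho_0$. Proposition 2, applied to $A_{\rho_0}$, gives
$$\operatorname{rk}A_\rho=\operatorname{rk}A_{\rho_0},\qquad \det A_\rho\ge\theta(\rho,A)^{\operatorname{rk}(A_{\rho_0})/n}\det A_{\rho_0}. \tag{3}$$

## 4. Ranks over arbitrary groups

Call a representation $\sigma\colon Q\to GL_n(\mathbb C)$ *neutral* if $\operatorname{rk}B_\sigma=n\operatorname{rk}B$ for every tracial algebra $M$ and every matrix $B$ over $M[Q]$. Neutrality passes to subgroups. Allowing arbitrary $M$ is what will let us treat arbitrary $G$.

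**Proposition 3.** *Every finite-dimensional representation of a free group is neutral.*

*Proof.* We may assume that the free group $\mathbb F$ has a finite basis $g_1,\dots,g_m$. Put $g_0=1$.

*Step 1: linearisation.* We have
$$\operatorname{rk}\begin{pmatrix}B'&-C\\E&g_iI_d\end{pmatrix}=d+\operatorname{rk}(B'+Cg_i^{-1}E).$$
The same identity holds after twisting, with $nd$ in place of $d$. Using it with $i=0$ we shorten words, and using it with $i>0$ we remove inverses of generators. So we may assume that
$$B=\sum_{i=0}^m a_i\otimes g_i,$$
where the $a_i$ are $l\times k$ matrices over $M$. In this proof matrices act on columns. Thus $a_i$ maps $\mathcal H=L^2(M)^k$ to $\mathcal H'=L^2(M)^l$.

*Step 2: a formula for the kernel.* We claim that
$$\dim\ker B=\max(\dim U-\dim U'), \tag{4}$$
where $U\subset\mathcal H$ and $U'\subset\mathcal H'$ range over closed submodules with $a_iU\subset U'$ for all $i$. For $M=\mathbb C$ this is the familiar shrunk subspace formula; see [MSY], and compare Friedman's maximum excess [Fr].

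Restricting $B$ to a map $U\otimes\ell^2\mathbb F\to U'\otimes\ell^2\mathbb F$ proves "$\ge$".

For equality, let $U$ be the closed span of all values $\xi(x)$, where $\xi\in\ker B\subset\ell^2(\mathbb F;\mathcal H)$ and $x\in\mathbb F$. Put $U'=\overline{\sum_ia_iU}$. The restricted map has the same kernel as $B$, so it suffices to show that its image is dense.

Take a source copy and a target copy of $\mathbb F$, and join each source $x$ to the targets $g_ix$. This graph is a tree: it is the universal cover of the graph with two vertices joined by $m+1$ edges.

Given $\xi\in\ker B$, delete the edge from $x$ to $g_ix$. Let $\xi'$ agree with $\xi$ on the sources in the component of $x$, and vanish elsewhere. Then $B\xi'$ vanishes at every target except $g_ix$, where it equals $a_i\xi(x)$. These vectors span a dense subspace of $U'\otimes\ell^2\mathbb F$, because $\ker B$ is invariant under right translation. This proves (4).

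*Step 3: doubling.* Let $(W,\sigma)$ be a nonzero finite-dimensional representation. For a closed submodule $U$ of $\mathcal H\otimes W$ or $\mathcal H'\otimes W$, put $d(U)=\dim U/\dim W$.

A *pair over $W$* is a pair $(U,U')$ with $(a_i\otimes\sigma(g_i))U\subset U'$ for all $i$. Its *excess* is $d(U)-d(U')$. By (4), the largest excess is
$$\kappa(W)=\dim\ker B_\sigma/\dim W.$$
Tensoring a pair over the trivial representation $\mathbb C$ with $W$ shows that $\kappa(W)\ge\kappa(\mathbb C)$. Put $\kappa=\sup_W\kappa(W)\le k$. We must show that $\kappa(\mathbb C)\ge\kappa$.

A pair over $W$ gives two pairs over $W\otimes W$ with the same excess: its tensor product with $W$, and the image of that under the flip of the two factors. Their intersection and their closed sum are again pairs. Call the closed sum the *double*.

The excesses of the intersection and the double add up to twice the original excess, and the intersection has excess at most $\kappa$. So if the original excess is at least $\kappa-\varepsilon$, the double has excess at least $\kappa-2\varepsilon$.

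Fix an integer $J\ge1$ and $\varepsilon>0$, and put $\eta=k/J$. Start with a pair of excess at least $\kappa-\varepsilon$ and double it $J$ times. The numbers $d(U)$ are nondecreasing and lie in $[0,k]$. At some stage we therefore have a pair $(U,U')$ over some $W$, with double $(Z,Z')$, such that
$$d(U)-d(U')\ge\kappa-2^J\varepsilon,\qquad d(Z)\le d(U)+\eta. \tag{5}$$

*Step 4: descent.* Choose an ordered basis of $W$. For a closed submodule $Y\subset\mathcal K\otimes W$, let $\operatorname{gr}_qY\subset\mathcal K$ be the closure of the set of $q$-th coordinates of those elements of $Y$ whose later coordinates vanish. Additivity of dimension gives $\sum_q\dim\operatorname{gr}_qY=\dim Y$.

Put $E_q=\operatorname{gr}_qU\subset\mathcal H$. Put $Z_q=\operatorname{gr}_qZ\subset\mathcal H\otimes W$, using the last tensor factor. By the definition of the double, $Z_q$ contains both $U$ and $E_q\otimes W$.

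The average of $d(Z_q)$ over $q$ is $d(Z)$, and the average of $\dim E_q$ is $d(U)$. By (5), some $q$ satisfies
$$\bigl(d(Z_q)-d(U)\bigr)+\bigl(d(Z_q)-\dim E_q\bigr)\le2\eta .$$
Both summands are nonnegative. In particular, $\dim E_q\ge d(U)-2\eta$.

Let $E'=\overline{\sum_ia_iE_q}$. Each $\sigma(g_i)$ is invertible, so $E'\otimes W$ lies in the closed span of the spaces $(a_i\otimes\sigma(g_i))Z_q$. Each of these maps sends $U$ into $U'$, and $d(Z_q)-d(U)\le2\eta$. Hence $\dim E'\le d(U')+2(m+1)\eta$. Thus
$$\kappa(\mathbb C)\ge\dim E_q-\dim E'\ge\kappa-2^J\varepsilon-2(m+2)k/J .$$
Let $\varepsilon\to0$, and then $J\to\infty$. $\square$

**Corollary 4.** *Every finite-dimensional representation of a group in $\mathcal F$ is neutral.*

*Proof.* The property passes to directed unions because matrices have finite support.

Suppose that $K\lhd Q$ has the property and that $Q/K$ is amenable. By (2), the slice $(B_\sigma)_j$ has the same rank as $(B_j)_\sigma$, namely $n\operatorname{rk}B_j$. Now apply Lemma 1. $\square$

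The usual cocycle of a lattice now lets us move from an arbitrary group into $\mathcal F$.

**Proposition 5.** *Let $L$ be a second countable locally compact group. Let $\sigma\colon L\to GL_n(\mathbb C)$ be a continuous representation whose restriction to some lattice $\Lambda$ is neutral. Then (R) holds for $\rho=\sigma\circ f$, for every group $G$ and every homomorphism $f\colon G\to L$.*

*Proof.* We may assume that $G$ is finitely generated. Through $f$, it acts on $X=L/\Lambda$ preserving a probability measure. Choose a Borel section $\beta\colon X\to L$, and put
$$c(g,x)=\beta(gx)^{-1}f(g)\beta(x)\in\Lambda .$$

Let $M=L^\infty(X)\rtimes G$, with canonical unitaries $u_g$. In $M\bar\otimes\mathcal N(\Lambda)$ define
$$w_g=\sum_{\lambda\in\Lambda}u_g1_{\{c(g,\cdot)=\lambda\}}\otimes\lambda .$$
The identity $c(gh,x)=c(g,hx)c(h,x)$ shows that $w$ is a unitary representation. Also $\tau(w_g)=0$ for $g\ne1$. So substituting $w_g$ for $g$ preserves ranks. We denote the substitution by $A\mapsto A(w)$.

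Choose $Y\subset X$ of measure at least $1-\varepsilon$ on which the functions $c(g,\cdot)$, for $g\in\operatorname{supp}A$, take finitely many values. Then $B=A(w)1_Y$ is a matrix over $M[\Lambda]$.

The function $T=\sigma\circ\beta$ is an invertible matrix over $\mathcal U(M)$, and $T^{-1}\rho(g)u_gT=u_g\,\sigma(c(g,\cdot))$. Hence
$$B_\sigma=(I_r\otimes T)^{-1}A_\rho(w)(I_s\otimes T)1_Y .$$
It follows that
$$|\operatorname{rk}B-\operatorname{rk}A|\le s\varepsilon,\qquad|\operatorname{rk}B_\sigma-\operatorname{rk}A_\rho|\le ns\varepsilon .$$
By neutrality, $\operatorname{rk}B_\sigma=n\operatorname{rk}B$. Let $\varepsilon\to0$. $\square$

*Proof of Theorem C(1).* Assume that $G$ is finitely generated. If $\rho$ factors through $f\colon G\to Q$ with $Q\in\mathcal F$, apply Corollary 4 and Proposition 5 to the discrete group $L=\Lambda=f(G)$. This includes the case $n=1$.

If $n=2$, then by (3) we may assume that $\rho$ takes values in
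$$L=\{g\in GL_2(\mathbb C):|{\det}_{\mathbb C}\,g|=1\}.$$
The figure-eight knot group is free-by-cyclic and embeds as a lattice in $SL_2(\mathbb C)$ [Ri]. It is therefore a lattice in $L$ that belongs to $\mathcal F$. Apply Corollary 4 and Proposition 5. $\square$

## 5. Representations with amenable image

*Proof of Theorem C(2).* Formula (R) holds by part (1). By (3), we may assume that $\rho$ is unimodular.

Put $B=(A\ \ \sqrt\varepsilon I)$, and take slices with respect to $K=\ker\rho$. By (2),
$$(B_\rho)_j=T(B_j\otimes I_n)T'$$
for gauges $T,T'$ depending on $j$.

The matrix $B_jB_j^*$ is a compression of $\widehat B\widehat B^*$, so it is at least $\varepsilon$. The same holds for $(B_\rho)_j(B_\rho)_j^*$. Write $B_j=(B_jB_j^*)^{1/2}W$ with $WW^*=I$, and put $h=T'T'^*$. Multiplicativity of $\Delta$ gives
$$2\log\det(B_\rho)_j=2n\log\det B_j+\tau\log\bigl((W\otimes I_n)h(W\otimes I_n)^*\bigr).$$

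By operator concavity of the logarithm, the last term is at least $\tau((W^*W\otimes I_n)\log h)$. This is zero, because $\log h$ is block diagonal with traceless complex $n\times n$ blocks.

The spectra stay in a fixed compact subset of $(0,\infty)$, so Lemma 1 allows us to pass to the limit. We obtain
$$\tau\log(\varepsilon+A_\rho A_\rho^*)\ge n\,\tau\log(\varepsilon+AA^*).$$
Subtract $n(r-\operatorname{rk}A)\log\varepsilon$ from both sides, and let $\varepsilon\downarrow0$. By (R), the result is $\det A_\rho\ge(\det A)^n$. $\square$

## 6. Gaussian elimination over locally indicable groups

Let $H$ be locally indicable. By Jaikin-Zapirain and López-Álvarez [JL], the division closure $\mathcal D(H)$ of $\mathbb CH$ in $\mathcal U(\mathcal N(H))$ is a skew field. The von Neumann rank of a matrix over $\mathbb CH$ is thus its rank over $\mathcal D(H)$.

Let $\varphi\colon H\to\mathbb Z$ be onto, with kernel $K$, and let $\varphi(t)=1$. The powers of $t$ are linearly independent over $\mathcal D(K)$. So $\mathcal D(H)$ is the Ore field of fractions of the skew Laurent polynomial ring $\mathcal D(K)[t^{\pm1}]$, and it embeds in the skew Laurent series field.

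We write
$$x=\sum_dx_{[d]},\qquad x_{[d]}\in\mathcal D(K)t^d,$$
and call the $x_{[d]}$ the *components* of $x$. If the lowest nonzero component is $yt^m$, then $m$ is the *order* of $x$, and $y\in\mathcal D(K)$ is its *leading coefficient*.

A square matrix over $\mathcal D(H)$ is *pivoted* if all its leading principal submatrices are invertible. Its *pivots* are the successive $1\times1$ Schur complements. After permuting rows and columns, a matrix of rank $k$ has a pivoted upper left $k\times k$ corner.

### 6.1. Passing to leading coefficients

The next lemma is the main step. It replaces all pivots by their leading coefficients while keeping the entries in the group ring.

**Lemma 6.** *Let $R$ be $\mathbb Z$ or $\mathbb C$. Let $A$ be a pivoted $k\times k$ matrix over $RH$ whose pivots have leading coefficients $y_1,\dots,y_k$. There are integers $b_1\ge\dots\ge b_k=0$ and pivoted matrices $A_N$ over $RK$, for $N\ge1$, with the following properties.*

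1. *The pivots of $A_N$ are the elements $t^py_it^{-p}$, for $1\le i\le k$ and $-b_i\le p\le N+b_i$.*
2. *For every unimodular representation $\rho$ of $H$,*
$$\limsup_{N\to\infty}\tfrac1N\log\Delta((A_N)_\rho)\le\log\Delta(A_\rho).$$

*Proof.* Multiplying a column on the right by a power of $t$ multiplies the corresponding pivot on the right by that power. It changes neither the $y_i$ nor $\Delta(A_\rho)$. So we may assume that all pivots have order $0$.

Extend the notation of Section 2 to $x\in\mathcal D(H)$ by
$$\widehat x(p,q)=t^px_{[q-p]}t^{-q}\in\mathcal D(K)\qquad(p,q\in\mathbb Z).$$
This map is additive and multiplicative, and each entry of a product is a finite sum.

Put $I_i=[-b_i,N+b_i]\cap\mathbb Z$. Let $A_N$ be the submatrix of $\widehat A$ whose rows and columns are indexed by the pairs $(i,p)$ with $p\in I_i$, in lexicographic order.

We choose the $b_i$ and prove (1) by induction on $k$. For the induction we allow all pivoted matrices over $\mathcal D(H)$ whose pivots have order $0$. Write
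$$A=\begin{pmatrix}x&v\\u&C\end{pmatrix},\qquad A'=C-ux^{-1}v,$$
where $x$ is the first pivot. Take $b_2,\dots,b_k$ from the induction hypothesis for $A'$. Choose $b\ge0$ such that all nonzero entries of $u$ and $v$ have order at least $-b$. Set $b_1=b_2+b$. If $k=1$, set $b_1=0$.

The first diagonal block of $A_N$ is the restriction of $\widehat x$ to $I_1\times I_1$. It is upper triangular with diagonal entries $t^py_1t^{-p}$. Since $I_1$ is an interval, its inverse is the restriction of $\widehat{x^{-1}}$.

The Schur complement of this block has, in position $((i,p),(j,q))$, the entry
$$\widehat{C_{ij}}(p,q)-\sum_{p',q'\in I_1}\widehat{u_i}(p,p')\,\widehat{x^{-1}}(p',q')\,\widehat{v_j}(q',q).$$
In the corresponding sum over all integers $p',q'$, a nonzero term must satisfy
$$p-b\le p'\le q'\le q+b.$$
As $p,q\in I_2$, this forces $p',q'\in I_1$. So the two sums agree, and the Schur complement is exactly $A'_N$. This proves (1).

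For (2), let $C_N$ be the submatrix of $\widehat{A_\rho}$ with the same index set. By equation (2), it differs from $(A_N)_\rho$ by gauges, so it has the same regular determinant.

The matrix $\widehat{A_\rho}$ is banded. The submatrix $C_N$ contains all rows and columns with $0\le p\le N$, and boundedly many others. Thus $\|C_N\|\le\|A_\rho\|$, and the moments of $N^{-1}\mu_{C_N}$ converge to those of $\mu_{A_\rho}$. Apply (P2). $\square$

### 6.2. A complexity that decreases

We use a version of Hughes's induction [H], as developed in [DHS, Gr, JL]. We prove what we need.

An *expression over $H$* is a finite formal sum $e=w_1+\dots+w_l$ of words. A *word* is a formal product
$$w=c\,e_1^{-1}\cdots e_m^{-1}h,\qquad m\ge0,\quad c\in\mathbb C,\quad h\in H.$$
We call $h$ the *label* of $w$. The $e_j$ must be previously constructed reduced expressions with nonzero value in $\mathcal D(H)$. Here an expression is *reduced* if one of its words has label $1$.

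The *subexpressions* of $e$ are the $e_j$ in its words and, recursively, their subexpressions. The labels of $e$ are those of its words and of its subexpressions. In formulas we identify an expression with its value.

Using the natural (Hessenberg) sum $\oplus$ of ordinals, define the *complexity* by
$$o(w)=\bigoplus_{j}\omega^{o(e_j)},\qquad o(e)=\bigoplus_i\omega^{o(w_i)} .$$
The natural sum is strictly increasing in each argument, and the ordinals below any $\omega^\alpha$ are closed under it. All our ordinals are below $\varepsilon_0$, so they satisfy $\alpha<\omega^\alpha$. In particular, $o(e_j)<o(w)<o(e)$ when $w$ is a word of $e$.

Conjugating all labels by a group element conjugates the value and preserves complexity. By moving group elements to the right, we obtain the following rules.

- A product of words $w,w'$ is a word of complexity $o(w)\oplus o(w')$.
- A nonzero expression $e$ equals $e'h$, with $e'$ reduced, $h\in H$ and $o(e')=o(e)$.
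- Its inverse is the word $(h^{-1}e'h)^{-1}h^{-1}$, of complexity $\omega^{o(e)}$.

The values of expressions therefore form a skew field containing $\mathbb CH$, which must be $\mathcal D(H)$. So every nonzero $x\in\mathcal D(H)$ has a *presentation* $x=eh$ with $e$ reduced and $h\in H$. The complexity of the presentation is $o(e)$. It equals $1$ exactly when $e$ is a single scalar.

**Lemma 7.** *Let $x=eh$ be a presentation over $H$, and let $y$ be the leading coefficient of $x$.*

1. *If all labels of $e$ lie in $K$, then $y=eh'$ with $h'\in K$.*
2. *Otherwise $y$ has a presentation over $K$ of complexity less than $o(e)$.*

*Proof.* Part (1) is clear.

Call a word *homogeneous of degree $d$* if its factors $e_j$ are expressions over $K$ and its label has image $d$ under $\varphi$. Products of homogeneous words are homogeneous. A nonzero sum of homogeneous words of one degree is a reduced expression over $K$ times a group element, and its inverse is a homogeneous word.

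Part (2) therefore follows from this claim.

> If $e$ is reduced and has a label outside $K$, then each component $e_{[d]}$ is the value of a sum $f_d$ of homogeneous words of degree $d$, with $o(f_d)<o(e)$.

We argue by induction on $o(e)$. Let $w=c\,e_1^{-1}\cdots e_m^{-1}h$ be a word of $e$ that is not homogeneous. Consider a factor $e_j$ that has a label outside $K$.

By induction, the components of $e_j$ have expressions $f'_d$ as in the claim, with $o(f'_d)<o(e_j)$. Let $f=f'_{d_0}$ be the lowest one with nonzero value. Then
$$e_j^{-1}=\sum_{\nu\ge0}\Bigl(-f^{-1}\sum_{d>d_0}f'_d\Bigr)^\nu f^{-1}.$$
Each component of this series is a finite sum of products of the word $f^{-1}$ and words of the $f'_d$. All these words have complexity below $\omega^{o(e_j)}$, and hence so do their products.

Expand every such factor of $w$ in this way, and leave the other factors unchanged. Each component of $w$ becomes a finite sum of homogeneous words of complexity below $o(w)$. Such a sum has complexity below $\omega^{o(w)}$.

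A homogeneous word $w$ of $e$ contributes $\omega^{o(w)}$ to one component and nothing to the others. So the claim holds if some word of $e$ is not homogeneous.

If all words of $e$ are homogeneous, then two of them have different degrees, since $e$ is reduced and has a label outside $K$. Each component then omits at least one word, and the claim again follows. $\square$

**Lemma 8.** *A nonzero expression $e$ over $H$ is the last pivot of a pivoted matrix over $\mathbb CH$ whose other pivots are subexpressions of $e$.*

*Proof.* We construct formulas $x=a-uP^{-1}v$ with $a,u,v,P$ over $\mathbb CH$ and $P$ pivoted. For $x\in\mathbb CH$, take $P$ empty.

Given such formulas for $x_1$ and $x_2$, use $P=\operatorname{diag}(P_1,P_2)$ for the sum. For the product, use
$$P=\begin{pmatrix}P_1&v_1u_2\\0&P_2\end{pmatrix},\quad u=(u_1\ \ a_1u_2),\quad v=\begin{pmatrix}v_1a_2\\v_2\end{pmatrix},\quad a=a_1a_2 .$$
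In both cases the pivots of $P$ are those of $P_1$ and $P_2$.

If $x\ne0$, then $P'=\begin{pmatrix}P&v\\u&a\end{pmatrix}$ is pivoted, with the additional pivot $x$. The last diagonal entry of $P'^{-1}$ is $x^{-1}$, which gives a formula for $x^{-1}$.

Follow the construction of $e$ using these operations, and take $P'$ for $x=e$. $\square$

## 7. Proof of Theorem B

Passing to a normal subgroup of finite index replaces $A$ by the finite matrix $\widehat A$. This multiplies its spectral measure by the index. So we may assume that $G$ is locally indicable. Put $\mathcal E=\mathcal E(\mathcal N(G))$.

We show that **every nonzero element of $\mathcal D(G)$ is a unit of $\mathcal E$**. We use induction on the complexity of a presentation $eh$. It suffices to treat $e$.

Let $H$ be generated by the labels of $e$. If $H$ is trivial, then $e$ is a nonzero scalar. Otherwise choose an epimorphism $\varphi\colon H\to\mathbb Z$. Some label of $e$ lies outside its kernel.

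Let $A$ be the matrix over $\mathbb CH$ given by Lemma 8. By Lemma 7, the leading coefficients $y_i$ of all its pivots, including the last, have presentations of complexity below $o(e)$. By induction they are units of $\mathcal E$.

Formula (1) and Lemma 6(1) give
$$\Delta(A_N)=\prod_i\Delta(y_i)^{N+2b_i+1}.$$
Lemma 6(2), for the trivial representation, now gives
$$\Delta(A)\ge\prod_i\Delta(y_i)>0.$$

The pivots of $A$ other than $e$ are units of $\mathcal E$, again by induction. Formula (1) therefore shows that $e\in\mathcal E$ and $\Delta(e)>0$. This completes the induction.

Finally, let $A$ be any nonzero matrix over $\mathbb CG$. It has a pivoted submatrix $B$ of size $\operatorname{rk}A$, after permuting rows and columns. All pivots of $B$ are units of $\mathcal E$. By (P1) and (1), $\det A\ge\Delta(B)>0$. $\square$

## 8. Proof of Theorem A

**Proposition 9.** *Let $Q$ be residually rationally solvable and let $\sigma$ be a unimodular representation of $Q$. Then $\Delta(A_\sigma)\ge1$ for every pivoted matrix $A$ over $\mathbb ZQ$.*

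*Proof.* Let $(Q_j)$ be the defining chain. A nontrivial finitely generated subgroup has nontrivial image in some $Q_j/Q_{j+1}$, where $Q_j$ contains it. So $Q$ is locally indicable. It is also sofic.

Call a pivoted matrix $A$ over $\mathbb ZQ$ *bad* if $\Delta(A_\sigma)<1$. Suppose that bad matrices exist. Choose one, together with presentations of its pivots, so that the largest complexity $\alpha$ of these presentations is as small as possible.

*Case 1: $\alpha=1$.* The pivots have the form $c_ih_i$, with $c_i\in\mathbb C^\times$ and $h_i\in Q$. Let $A^{(i)}$ be the leading principal submatrix of size $i$.

Subtracting $c_ih_i$ from the last diagonal entry of $A^{(i)}$ gives a matrix of rank $i-1$. By (P4), its twist has rank $n(i-1)$, and $A^{(i-1)}_\sigma$ has full rank $n(i-1)$. Hence the Schur complement of $A^{(i-1)}_\sigma$ in $A^{(i)}_\sigma$ is $c_i\sigma(h_i)h_i$.

By (1), unimodularity and (P4),
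$$\Delta(A_\sigma)=\prod_i|c_i|^n=\Delta(A)^n\ge1,$$
a contradiction.

*Case 2: $\alpha>1$.* An expression with only trivial labels can be replaced by a scalar. So we may assume that each of our expressions of complexity $\alpha$ has a nontrivial label. Choose $J$ so that $Q_J$ contains none of these finitely many nontrivial labels.

Let $H$ be generated by the support of $A$ and all group elements in the presentations. Suppose that $H\le Q_j$ and that its image in $Q_j/Q_{j+1}$ is nontrivial. This image is free abelian of some rank $d>0$. Choose an epimorphism $\varphi\colon H\to\mathbb Z$ that factors through it.

By Lemma 6(2), the matrix $A_N$ is bad for large $N$. By Lemmas 6(1) and 7, its pivots have presentations over $\ker\varphi$. Each new expression is either a conjugate of the old one or has strictly smaller complexity. The new matrix and presentations involve a finitely generated subgroup of $Q_j$ whose image in $Q_j/Q_{j+1}$ has rank less than $d$.

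Repeat this step. When the rank reaches zero, all the data lie in $Q_{j+1}$. After finitely many steps we reach a bad matrix whose presentations are all over $Q_J$.

A remaining expression of complexity $\alpha$ would be a conjugate of an original one. Since $Q_J$ is normal, it would have a label outside $Q_J$. So all complexities are now below $\alpha$, contradicting minimality. $\square$

**Proposition 10.** *Let $Q\in\mathcal R$ and let $\sigma$ be a unimodular representation of $Q$. Then $\det(TB_\sigma T')\ge1$ for every matrix $B$ over $\mathbb ZQ$ and all gauges $T,T'$.*

*Proof.* The case $B=0$ is trivial. First let $Q$ be residually rationally solvable. After permutations, $B$ has a pivoted corner $A$ of size $k=\operatorname{rk}B$. By (P4), $TB_\sigma T'$ has rank $nk$. Its corner of size $nk$ has regular determinant $\Delta(A_\sigma)\ge1$, by Proposition 9. Now apply (P1).

The assertion passes to directed unions. Suppose that it holds for $K\lhd Q$ and that $Q/K$ is amenable. By (2), the slices of $TB_\sigma T'$ have the form $T_j(B_j)_\sigma T'_j$, with gauges $T_j,T'_j$ and with $B_j$ over $\mathbb ZK$. Their determinants are at least $1$. Lemma 1 and (P2) give the assertion for $Q$. $\square$

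*Proof of Theorem A.* We may assume that $G$ is finitely generated. Write $\rho=\sigma\circ f$, where $f\colon G\to Q$ and $Q\in\mathcal R$. By (3) and (P4), we may assume that $\sigma$ is unimodular. We must then show that $\det A_\rho\ge1$.

Take a sofic approximation $p_j\colon G\to\operatorname{Sym}(X_j)$, and regard permutations as matrices. Put
$$B^{(j)}=\sum_g(A_g\otimes p_j(g))\,f(g).$$
This is a matrix over $\mathbb ZQ$, so $\det B^{(j)}_\sigma\ge1$ by Proposition 10. The norms of the matrices $B^{(j)}_\sigma$ are at most $\sum_g\|A_g\|\|\rho(g)\|$.

Expand the $m$-th moment of $|X_j|^{-1}\mu_{B^{(j)}_\sigma}$. For $g_i,h_i\in\operatorname{supp}A$, put $w=g_1h_1^{-1}\cdots g_mh_m^{-1}$. The corresponding term is
$$\operatorname{Tr}\Bigl(\prod_i(A_{g_i}\otimes\rho(g_i))(A_{h_i}\otimes\rho(h_i))^*\Bigr)\cdot\tau(f(w))\cdot\frac{\operatorname{Tr}\prod_ip_j(g_i)p_j(h_i)^{-1}}{|X_j|}.$$
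The product of the last two factors tends to $1$ if $w=1$, and to $0$ otherwise. So the moments converge to those of $\mu_{A_\rho}$. By (P2), $\det A_\rho\ge1$. $\square$

*Proof of Corollary D.* Apply Theorem A or B to the boundary matrices to obtain determinant class.

Formula (R) holds by [BJ] or [KS]. For virtually locally indicable groups, use (2) to pass to a normal subgroup of finite index. This gives the statement about acyclicity.

For $G\in\mathcal R$, each nonzero boundary matrix $A$ satisfies, by (D) and (P1),
$$-n\operatorname{rk}A\cdot\log\max_{g\in\operatorname{supp}A}\|\rho(g)^{-1}\|\ \le\ \log\det A_\rho\ \le\ n\operatorname{rk}A\cdot\log\sum_g\|A_g\|\|\rho(g)\| .$$
Summing over the boundary matrices gives the torsion bound. $\square$
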